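# Recurrent sandpiles on $K_{m,n}$ and the Schur positivity of $\Delta_{s_\lambda}e_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dukes and Le Borgne attached a $q,t$-Narayana polynomial to the sorted recurrent configurations of the sandpile model on $K_{m,n}$. We enumerate all recurrent configurations by a pair of statistics whose distribution is symmetric in $q,t$ and in $m,n$. The enumeration has an $\mathfrak S_{m-1}\times\mathfrak S_n$-equivariant form, whose invariant part is the $q,t$-Narayana polynomial. To prove this we give a positive combinatorial formula for $\Delta_{e_{\beta_1}}\cdots\Delta_{e_{\beta_l}}e_n$ for arbitrary $\beta$. We also prove the 1999 conjecture of Bergeron, Garsia, Haiman and Tesler that $\Delta_{s_\lambda}e_n$ is Schur positive.

## 1. Introduction

Let $\tilde H_\mu$ be the modified Macdonald polynomials and $B_\mu=\sum_{(i,j)\in\mu}q^{j-1}t^{i-1}$. Define $\Delta_f\tilde H_\mu=f[B_\mu]\tilde H_\mu$. In degree $n$, the operator $\Delta_{e_n}$ is $\nabla$. We write $\mathbb N=\{0,1,\dots\}$.

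### Previous results

Dukes and Le Borgne [DL] identified the recurrent configurations on $K_{m,n}$ with decorated parallelogram polyominoes, and the sorted ones with polyominoes. They conjectured that the resulting $q,t$-Narayana polynomial $F_{m,n}(q,t)$ is symmetric in $q,t$ and in $m,n$. Aval, D'Adderio, Dukes, Hicks and Le Borgne [ADDHL] proved this. Their theorem, combined with an identity of Haglund [Hag1] (see also [ABG]), gives
$$F_{m,n}(q,t)=(qt)^{m+n-1}\langle\Delta_{h_{m-1}}e_n,e_n\rangle. \tag{1}$$
The strongest later results I know are the following.

* Sorted recurrent configurations on clique-independent graphs give all of $\nabla e_n$ [DDILLV]. D'Adderio and Sgubin [DS] extend this to powers of $\nabla$.
* Positive $q,t$-formulas for $\Delta_fe_n$ are known for $f=e_n$ [CM1], $f=e_n^j$ [Me2], $f=e_j$ [DM], and $f=h_ie_j$ [BHMPS]. For general $f$ there are formulas at $t=1$ [IR] and at $t=0$ [HRS].
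* Bergeron, Garsia, Haiman and Tesler [BGHT] conjectured that $\Delta_{s_\lambda}e_n$ is Schur positive for all $\lambda$ and $n$. This is also Conjecture 3.20 in the arXiv version of [Hai], where Haiman proves the weaker statement for $\Delta_{s_\lambda}\nabla e_n$. Conjectures I–IV of [BGHT], which concern $\nabla$, are now theorems (see [GKQZ]). To my knowledge this one has remained open.

### New results

Fix $N\ge1$. Write $x\in\mathbb N$ as $x=Nr+a-1$ with $1\le a\le N$, and put $\xi_x=t^rX_a$.

A *strip* is a pair $(x,S)$, where $x\in\mathbb N$ is its *start* and $S$ is a finite, possibly empty, set of integer *labels*. Its *end* is $y=x+N|S|$. It has *cells* at positions $x,x+N,\dots,y-N$, which carry the elements of $S$ in increasing order.

Consider a list of strips $(x_1,S_1),\dots,(x_n,S_n)$ with ends $y_i$. It has *content* $\beta$ if each label $s$ occurs $\beta_s$ times. It is *admissible* if
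$$x_1<N\quad\text{and}\quad x_{i+1}<y_i\quad(1\le i<n).$$
Rank the strips by increasing start, breaking ties by their order in the list. Shift the strip of rank $j$ to the right by $j\varepsilon$, where $\varepsilon>0$ is infinitesimal. We write $c$ for the position of a cell and $\hat c$ for its shifted position. The words "left" and "right" refer to shifted positions.

* An *inversion* is a pair of cells with $\hat c'<\hat c<\hat c'+N$ in which $c'$ has the strictly smaller label.
* A *crossing* is a pair $i<j$ with $x_j<x_i<y_j$.

Let $\operatorname{inv}$ be the number of inversions, and $\operatorname{dinv}$ the number of inversions plus the number of crossings.

**Theorem A.** For all $n,N\ge1$ and $\beta\in\mathbb N^l$,
$$(\Delta_{e_{\beta_1}}\cdots\Delta_{e_{\beta_l}}e_n)(X_1,\dots,X_N)=\sum q^{\operatorname{dinv}}\,\xi_{x_1}\cdots\xi_{x_n},$$
where the sum is over admissible lists of $n$ strips with content $\beta$.

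The case $\beta=(n)$ is the shuffle theorem.

**Theorem B.** For every partition $\lambda$ and every $\mu\vdash n$, we have $\langle\Delta_{s_\lambda}e_n,s_\mu\rangle\in\mathbb N[q,t]$.

Now let $K_{m,n}$ have bottom vertices $1,\dots,n$, and top vertices $1,\dots,m-1$ together with the sink. Let $\kappa$ be a recurrent configuration. As in [DL], put $\operatorname{level}(\kappa)=\sum_v\kappa(v)-n(m-1)$.

List the bottom vertices as $a_1,\dots,a_n$ by decreasing height, breaking ties by decreasing name. Let $S_i$ be the set of non-sink top vertices of height $n-i$. With $N=n$, put
$$r_i=\kappa(a_i)+1+|S_1|+\dots+|S_{i-1}|-m,\qquad x_i=nr_i+a_i-1. \tag{2}$$
Define $\operatorname{dinv}(\kappa)$ from the list $(x_i,S_i)$. Let $A(\kappa)$ be the set of $a$ that precede $a+1$ when the $a_i$ are ordered lexicographically by $(r_i,i)$. Let $A'(\kappa)$ be the set of labels $s$ that lie to the right of $s+1$. Write $Q_A$ for the fundamental quasisymmetric functions.

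**Theorem C.** Let $m,n\ge1$.

(a) We have
$$\sum_{\kappa\text{ recurrent}}q^{\operatorname{dinv}(\kappa)}t^{\operatorname{level}(\kappa)}Q_{A(\kappa)}[X]\,Q_{A'(\kappa)}[Y]=\sum_{\lambda\vdash m-1}(\omega\Delta_{s_\lambda}e_n)[X]\;s_\lambda[Y].$$
This function is Schur positive in $X$ and $Y$ jointly. Its coefficient of $s_{(n)}[X]s_{(m-1)}[Y]$ is $(qt)^{1-m-n}F_{m,n}(q,t)$.

(b) The polynomial $R_{m,n}(q,t)=\sum_\kappa q^{\operatorname{dinv}(\kappa)}t^{\operatorname{level}(\kappa)}$, summed over all $m^{n-1}n^{m-1}$ recurrent configurations, satisfies
$$R_{m,n}(q,t)=R_{m,n}(t,q)=R_{n,m}(q,t).$$

For example, $R_{3,2}=R_{2,3}=3+3q+3t+q^2+qt+t^2$. Our proofs of the symmetries are algebraic, not bijective.

Several ideas come from earlier work. Carlsson and Mellit [CM2] computed $\nabla$ from Mellit's count of parabolic bundles, and we add Hecke modifications to their method. The statistic $\operatorname{inv}$ and the standardization argument are of the LLT type used in [HHLRU]. Formula (10) below generalizes the schedule formula of Haglund and Loehr (see [Hag2]). Springer actions were used for $\nabla e_n$ by Hikita [Hik].

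## 2. Quoted results

Put $M=(1-q)(1-t)$, $(u;q)_j=\prod_{i=0}^{j-1}(1-uq^i)$, $(q)_j=(q;q)_j$ and $[j]=(1-q^j)/(1-q)$. With the usual arms, legs, coarms and colegs, put
$$\eta_\mu=\prod_{\square\in\mu}(q^a-t^{l+1})(t^l-q^{a+1}),\qquad \Pi_\mu=\prod_{\square\ne(1,1)}(1-q^{a'}t^{l'}).$$
We use the following standard identities [GHT; Hag2, Ch. 2], for nonempty partitions.

* **(M1)** $e_n[X/M]=\sum_{\mu\vdash n}\tilde H_\mu/\eta_\mu$ and $e_n=\sum_{\mu\vdash n}MB_\mu\Pi_\mu\tilde H_\mu/\eta_\mu$.
* **(M2)** $\langle\tilde H_\mu,e_jh_{n-j}\rangle=e_j[B_\mu]$ for $\mu\vdash n$.
* **(M3)** $\langle\tilde H_\mu,\omega(\tilde H_\nu[MX])\rangle=\delta_{\mu\nu}\eta_\mu$ and $\Pi_\nu\tilde H_\mu[MB_\nu]=\Pi_\mu\tilde H_\nu[MB_\mu]$.
* **(M4)** $\tilde H_\mu[X;q,t]=\tilde H_{\mu'}[X;t,q]$.

Let $\mathbb F=\mathbb F_q$, and let $\theta$ be a nilpotent operator on an $n$-dimensional $\mathbb F$-space $V$. Define
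$$\operatorname{Fl}_\theta[X]=\sum\prod_aX_a^{\dim V_a/V_{a-1}},$$
summed over $\theta$-stable flags $0=V_0\subseteq V_1\subseteq\cdots$ exhausting $V$. Then $\operatorname{Fl}_\theta=\tilde H_\mu[X;q,0]$, where $\mu'$ is the Jordan type of $\theta$ [Me1, §2]. So (M2) gives
$$\langle\operatorname{Fl}_\theta,e_jh_{n-j}\rangle=q^{\binom j2}\,\#\{W:\theta V\subseteq W\subseteq V,\ \operatorname{codim}W=j\}. \tag{3}$$
By definition, $\operatorname{Fl}_\theta[X+X']=\sum_W\operatorname{Fl}_{\theta|W}[X]\operatorname{Fl}_{\theta|V/W}[X']$, summed over stable subspaces $W$. Combining this with the case $j=n$ of (3) gives
$$[X^\gamma]\,\omega\operatorname{Fl}_\theta=q^{\sum_a\binom{\gamma_a}2}\,\#\{\text{flags of type }\gamma\text{ with }\theta V_a\subseteq V_{a-1}\}. \tag{4}$$

Sums over $E$ always run over the bundles $E=\bigoplus_{i=1}^n\mathcal O(-r_i)$ on $\mathbb P^1_{\mathbb F}$ with $0\le r_1\le\dots\le r_n$.

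**Mellit's theorem** ([Me1, §5]; see also [CM2, §5.1]). For distinct $P_0,\dots,P_l\in\mathbb P^1(\mathbb F)$, as power series in $t$,
$$\sum_E\frac{t^{-\deg E}}{|\operatorname{Aut}E|}\sum_{\substack{\theta\in\operatorname{End}E\\ \text{nilpotent}}}\ \prod_{s=0}^l\operatorname{Fl}_{\theta(P_s)}[Z_s]=(-1)^n\sum_{\mu\vdash n}\frac{\prod_s\tilde H_\mu[Z_s]}{\eta_\mu}.$$

Cohomology is taken over $\overline{\mathbb F}$ with $\overline{\mathbb Q}_\ell$-coefficients, and $\operatorname{Fr}$ is geometric Frobenius.

**Springer theory** ([HS], [BM]). Let $\mathcal V$ be an $\mathbb F$-variety carrying vector bundles of ranks $n$ and $k$ with nilpotent endomorphisms $\theta$ and $\theta'$. Let $\widetilde{\mathcal V}\to\mathcal V$ parametrize pairs of stable complete flags. Then $\mathfrak S_n\times\mathfrak S_k$ acts on $H_c^*(\widetilde{\mathcal V})$, commuting with $\operatorname{Fr}$, and
$$\sum_{b\in\mathcal V(\mathbb F_{q^j})}\langle\operatorname{Fl}_{\theta_b},s_\mu\rangle\langle\operatorname{Fl}_{\theta'_b},s_\lambda\rangle=\sum_i(-1)^i\operatorname{Tr}\big(\operatorname{Fr}^j,H_c^i(\widetilde{\mathcal V})_{\mu,\lambda}\big). \tag{5}$$
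Here the subscript denotes the multiplicity space, and flags are counted over $\mathbb F_{q^j}$. This is the trace formula for the pullback of the two equivariant Springer sheaves, whose stalk traces are Green polynomials.

## 3. Hecke modifications

### Parabolic bundles

Let $\mathbf x=(x_1\le\dots\le x_n)$ with $x_i=Nr_i+a_i-1$. Over $\mathbb A^1$, identify $E=\bigoplus\mathcal O(-r_i)$ with the free $\mathbb F[z]$-module on $b_1,\dots,b_n$. The fibre at $\infty$ has basis $z^{-r_i}b_i$. Let $V_a$ be spanned by those with $a_i\le a$, and write $E_{\mathbf x}$ for $E$ with this flag.

The group $\operatorname{Aut}E$ acts on the fibre through a parabolic subgroup. By the Bruhat decomposition, every $E$ with an $N$-step flag at $\infty$ is isomorphic to exactly one $E_{\mathbf x}$.

Give the monomial $z^db_i$ the *weight* $x_i+Nd$. The weight of a vector is the largest weight of its monomials. It records the pole order at $\infty$ and the position of the leading coefficient in the flag. Order monomials by weight, breaking ties by increasing $i$.

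A submodule of finite colength defines a subsheaf that equals $E$ near $\infty$. A map between such submodules is regular at $\infty$ and preserves every $V_a$ exactly when it does not raise weights. It is regular at $\infty$ and sends every $V_a$ into $V_{a-1}$ exactly when it strictly lowers weights.

Let $n_x=\#\{i:x_i=x\}$. Endomorphisms of $E_{\mathbf x}$ are block triangular, with arbitrary constant diagonal blocks of sizes $n_x$. Hence
$$|\operatorname{Aut}E_{\mathbf x}|=|\operatorname{End}E_{\mathbf x}|\prod_x(q^{-1};q^{-1})_{n_x}. \tag{6}$$

### Chains

Fix $P_1,\dots,P_l\in\mathbb F$, not necessarily distinct. A *chain of type $\beta$* is a sequence of submodules $E=E^0\supseteq\dots\supseteq E^l$ with $(z-P_s)E^{s-1}\subseteq E^s$ and $\dim E^{s-1}/E^s=\beta_s$.

A *filling* is a list of strips $(x_i,S_i)$ with the sorted starts $\mathbf x$. Picture a particle that begins at the shifted start of strip $i$ and jumps by $N$ at each time $s\in S_i$. For each jump, count the particles to the right of the jumping particle just before that time. Let $\alpha$ be the total over all jumps. Put $\iota(i)=\#\{j\le i:x_j=x_i\}$ and $\iota=\sum_{S_i\ne\emptyset}\iota(i)$.

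**Lemma 1.** The variety of chains of type $\beta$ is paved by affine spaces indexed by the fillings of content $\beta$. The stratum of a filling has dimension $\alpha-\sum_s\binom{\beta_s}2$. On it, $E^l$ has a basis $g_1,\dots,g_n$, varying algebraically, in which $g_i$ has leading term $z^{|S_i|}b_i$. Moreover,
$$\alpha=\operatorname{inv}-\iota+\sum_{\text{cells }c}\#\{j:x_j\ge c\}. \tag{7}$$

*Proof.* Suppose $E^{s-1}$ has a basis $g_i$ whose leading monomials are at the current particle positions. Choosing $E^s$ means choosing a subspace of codimension $\beta_s$ in $E^{s-1}/(z-P_s)E^{s-1}$. The Schubert cells of this Grassmannian are indexed by sets $I$ of size $\beta_s$. On the one indexed by $I$, the module $E^s$ has the basis
$$(z-P_s)g_i\quad(i\in I),\qquad g_j+\sum_{i\in I\text{ left of }j}c_{ij}g_i\quad(j\notin I),$$
with free parameters $c_{ij}$. Thus exactly the particles in $I$ jump. The number of parameters plus $\binom{\beta_s}2$ is the contribution of time $s$ to $\alpha$. Induction on $s$ gives the paving and the bases.

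A particle is to the right of a cell $c$ just before the time labelling $c$ if it either jumped over $c$ earlier or started to the right of $c$. The first case counts inversions. If $c$ lies in strip $i$, the second case counts $\#\{j:x_j\ge c\}-\#\{j\le i:x_j=c\}$. Since $\mathbf x$ is sorted, the subtracted term is $\iota(i)$ for the first cell of the strip and $0$ for the others. This proves (7). ∎

A *diagram* $C$ is a list of nonempty strips with weakly increasing starts. Let $p_x$ and $\delta_x$ count its strips starting and ending at $x$. Put
$$w_x=\#\{i:x_i<x<y_i\},\qquad \operatorname{wt}(C)=q^{\operatorname{inv}(C)}\prod_x\xi_x^{p_x}.$$
Then $w_0=\delta_0=0$ and $w_x+p_x=w_{x+1}+\delta_{x+1}$.

Deleting the empty strips of a filling gives a diagram $C$ and numbers $o_x=n_x-p_x$. Fillings with the same $(C,o)$ differ only in which $p_x$ of the $n_x$ strips starting at $x$ are nonempty. They have the same $\operatorname{inv}$. Summing over them,
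$$\sum\frac{q^{-\iota}}{\prod_x(q^{-1};q^{-1})_{n_x}}=\prod_x\frac{q^{-\binom{p_x+1}2}}{(q^{-1};q^{-1})_{p_x}(q^{-1};q^{-1})_{o_x}}=(-1)^n\prod_x\frac{q^{\binom{o_x+1}2}}{(q)_{p_x}(q)_{o_x}}. \tag{8}$$

From now on $X=X_1+\dots+X_N$, $e_\beta=\prod_se_{\beta_s}$, and $(-\xi;q)_\infty=\sum_oq^{\binom o2}\xi^o/(q)_o$.

**Proposition 2.** Summing over diagrams of content $\beta$,
$$\sum_{n\ge0}\Delta_{e_\beta}\big(e_n[X/M]\big)=\sum_C\operatorname{wt}(C)\prod_x\frac{(-\xi_x;q)_\infty}{(q)_{p_x}}.$$

*Proof.* Degree $0$ is trivial. In degree $n\ge1$, take $q\ge l$ and apply Mellit's theorem with $P_0=\infty$ and $Z_0=X$. Pair the alphabet $Z_s$ with $e_{\beta_s}h_{n-\beta_s}$ for $s\ge1$. As the points are distinct, a choice of subspaces in their fibres is the same as a chain. So (M1), (M2) and (3) give
$$(-1)^n\Delta_{e_\beta}\big(e_n[X/M]\big)=\sum_{\mathbf x}\frac{q^{\sum\binom{\beta_s}2}\prod_i\xi_{x_i}}{|\operatorname{Aut}E_{\mathbf x}|}\sum_{\text{chains}}\#\{\theta\in\mathcal I\text{ nilpotent}\},$$
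where $\mathcal I=\{\theta\in\operatorname{End}E_{\mathbf x}:\theta E\subseteq E^l\}$.

For $\theta\in\mathcal I$, the vector $\theta b_j$ is an arbitrary element of $E^l$ of weight at most $x_j$. The monomials that are not leading monomials of elements of $E^l$ correspond to the cells of the filling. So $\mathcal I$ has codimension $\sum_c\#\{j:x_j\ge c\}$ in $\operatorname{End}E_{\mathbf x}$.

The $b_i$ with $x_i=x$ are the largest monomials of weight at most $x$, and exactly $o_x$ of them are leading monomials in $E^l$. Hence the diagonal blocks of $\theta$ vary independently, and block $x$ ranges over all matrices with image in a fixed subspace of dimension $o_x$. Such a matrix is nilpotent if and only if its restriction to that subspace is. This has probability $q^{-o_x}$ by the Fine–Herstein theorem [FH].

By Lemma 1 and (6), a filling therefore contributes
$$\frac{q^{\operatorname{inv}-\iota-\sum o_x}\prod_i\xi_{x_i}}{\prod_x(q^{-1};q^{-1})_{n_x}}.$$
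Apply (8) and sum over the $o_x$. The coefficient of each $t^dX^\gamma$ on either side is rational in $q$, so equality for infinitely many $q$ suffices. ∎

## 4. Proof of Theorem A

We work in $\mathbb Q(q)[u][[t,X_1,\dots,X_N]]$. Define
$$K_f=\sum_{n,j\ge0}(-u)^j\Delta_{fe_j}\big(e_n[X/M]\big)=\sum_\mu f[B_\mu]\prod_{\square\in\mu}(1-uq^{a'}t^{l'})\,\frac{\tilde H_\mu}{\eta_\mu},$$
$$W_x(w,p)=\frac{(uq^w;q)_p}{(q)_p}\cdot\frac{(-\xi_x;q)_\infty}{(-uq^w\xi_x;q)_\infty},\qquad W_x(w,-1)=0.$$

**Lemma 3.** $K_{e_\beta}=\sum_C\operatorname{wt}(C)\prod_xW_x(w_x,p_x)$, summed over diagrams of content $\beta$.

*Proof.* Apply Proposition 2 with content $(\beta,j)$. Such a diagram arises from a unique $C$ of content $\beta$ by adding cells with a new largest label. A new cell creates one inversion for each strip of $C$ whose shifted interval contains it in the interior. There are two ways to add a cell at position $x$.

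* Extend one of the $\delta_x$ strips ending at $x$. The choices create $w_x,w_x+1,\dots,w_x+\delta_x-1$ inversions.
* Insert a one-cell strip after $i$ of the $p_x$ old strips starting at $x$. This creates $w_x+i$ inversions.

Weight each new cell by $-u$. The factor $1/(q)_{p_x}$ in Proposition 2 is then replaced by
$$(uq^{w_x};q)_{\delta_x}\sum_{j\ge0}\binom{p_x+j}{j}_q\frac{(-uq^{w_x}\xi_x)^j}{(q)_{p_x+j}}=\frac{(uq^{w_x};q)_{\delta_x}}{(q)_{p_x}\,(-uq^{w_x}\xi_x;q)_\infty}.$$
Finally, $\prod_x(uq^{w_x};q)_{\delta_x}=\prod_x(uq^{w_x};q)_{p_x}$, because $(uq^w;q)_j=(u;q)_{w+j}/(u;q)_w$ and $w_x+p_x=w_{x+1}+\delta_{x+1}$. ∎

Put $\bar w_x=w_x+\mathbf 1_{x<N}$ and $\bar K=\sum_C\operatorname{wt}(C)\prod_xW_x(\bar w_x,p_x)$, again summed over content $\beta$.

**Lemma 4.** $(1-u)(\bar K-K_{e_\beta})=uM\,K_{e_1e_\beta}$.

*Proof.* The definition of $W=W_x$ gives directly
$$\begin{aligned}
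(1-q^{p+1})W(w,p+1)&=(1-uq^{w+p})W(w,p),\\
(1-uq^w)W(w+1,p)&=(1+uq^w\xi_x)(1-uq^{w+p})W(w,p),\\
W(w+1,p)-W(w,p)&=uq^w\big(W(w+1,p-1)+\xi_xW(w,p)\big).
\end{aligned}\tag{9}$$
For a diagram $C$ of content $\beta$ and $c\ge0$, put
$$\Psi_c=(1-uq^{w_c+\delta_c})\prod_xW_x(w_x+\mathbf 1_{c\le x<c+N},\,p_x),$$
$$\Psi'_c=(1-uq^{w_c+p_c})\prod_xW_x(w_x+\mathbf 1_{c<x<c+N},\,p_x).$$
We compute $K_{e_1e_\beta}$ from Lemma 3 in two ways.

*The extra label is largest.* Add its cell to $C$ at position $c$, as in Lemma 3. The contribution is $\operatorname{wt}(C)$ times
$$q^{w_c}\Big([\delta_c]W_c(w_c+1,p_c)+\xi_c[p_c+1]W_c(w_c,p_c+1)\Big)\prod_{x\ne c}W_x(w_x+\mathbf 1_{c<x<c+N},p_x).$$
By the first two identities of (9), $u(1-q)$ times this expression is $\Psi_c-\Psi'_c$.

*The extra label is smallest.* Call it $0$. It occupies the first cell of a strip, at some position $c$. Fix $c$ and all the starts, and suppose this strip is followed by $j$ strips with start $c$. We claim that the total contribution is $q^j$ times the total contribution for $j=0$.

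All strips are nonempty. So both $\prod W_x$ and, by (7), $\alpha-\operatorname{inv}$ depend only on the multisets of starts and ends. We may therefore prove the claim with $\alpha$ in place of $\operatorname{inv}$, for each multiset of ends.

Call a particle *fresh* if it has not yet jumped. At any integer position, the fresh particles lie to the right of the others. Define the *state* to be the numbers of fresh and non-fresh particles at each position. The state determines the possible next moves, their contributions to $\alpha$, and the resulting states. The final state determines the ends and whether all strips are nonempty. The state after time $0$ does not depend on $j$, and time $0$ contributes $j$ plus a constant to $\alpha$. This proves the claim.

Now take $j=0$, put $c^+=c+N$, and delete the cell labelled $0$. If its strip survives, make it the first strip starting at $c^+$. This gives a diagram $C$ of content $\beta$. The operation is reversible, given $c$ and whether the strip survives. It preserves the order of strips with congruent starts modulo $N$, so it preserves all other inversions. The deleted cell was in exactly $w_{c^+}(C)$ inversions.

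Since $\xi_c=t^{-1}\xi_{c^+}$, the contribution summed over $j$ is $\operatorname{wt}(C)$ times
$$[p_c+1]W_c(w_c,p_c+1)\cdot\frac{q^{w_{c^+}}}{t}\Big(W_{c^+}(w_{c^+}+1,p_{c^+}-1)+\xi_{c^+}W_{c^+}(w_{c^+},p_{c^+})\Big)\prod_{x\ne c,c^+}W_x(w_x+\mathbf 1_{c<x<c^+},p_x).$$
By the first and third identities of (9), $ut(1-q)$ times this expression is $\Psi_{c+1}-\Psi'_c$.

Subtracting the two computations gives
$$uM\,K_{e_1e_\beta}=\sum_C\operatorname{wt}(C)\sum_{c\ge0}(\Psi_c-\Psi_{c+1}).$$
The inner sum telescopes. We have $\Psi_0=(1-u)\prod_xW_x(\bar w_x,p_x)$, and $\Psi_c$ tends $t$-adically to $(1-u)\prod_xW_x(w_x,p_x)$. ∎

Take the part of degree $n\ge1$ in Lemma 4, divide by $1-u$, and set $u=1$. The term $K_{e_\beta}$ vanishes, and by (M1) the right side becomes $\Delta_{e_\beta}e_n$. Expanding $(-\xi_x;q)_{\bar w_x}$ by the $q$-binomial theorem gives
$$\Delta_{e_\beta}e_n=\sum_{\substack{(C,o)\\ \sum(p_x+o_x)=n}}\operatorname{wt}(C)\prod_x\xi_x^{o_x}\,\frac{(q^{\bar w_x};q)_{p_x}}{(q)_{p_x}}\cdot\frac{q^{\binom{o_x}2}(q^{\bar w_x};q^{-1})_{o_x}}{(q)_{o_x}}. \tag{10}$$
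The two fractions are $h_{p_x}$ and $e_{o_x}$ evaluated at $(1,q,\dots,q^{\bar w_x-1})$.

It remains to match (10) with admissible lists. A list determines $(C,o)$ by sorting its strips by rank and removing the empty ones, and this preserves $\operatorname{inv}$. Put a dummy strip with end $N$ in front of the list. Deleting all strips with the largest start preserves admissibility. So every admissible list is built uniquely by inserting strips in increasing order of start.

The strips with start $x$ are inserted in runs. A run can follow any of the $\bar w_x$ strips already present whose end exceeds $x$, counting the dummy. It consists of any number of nonempty strips followed by at most one empty strip. The relative order of the nonempty strips is prescribed by $C$.

Number these slots $0,\dots,\bar w_x-1$ from the back of the list. Each strip inserted in slot $i$ creates exactly $i$ crossings. The generating function of the insertions is therefore $(h_{p_x}e_{o_x})(1,q,\dots,q^{\bar w_x-1})$, as in (10). This proves Theorem A. ∎

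## 5. A second point count

Fix $k\ge0$. For each $E$, let $\mathcal B_E$ be the variety of triples $(E',\phi,v)$ such that:

* $E'\subseteq E$ is a subsheaf, and $E/E'$ has length $k$ and is supported at $0$;
* $\phi\in\operatorname{Hom}(E',E)$, and $\phi(\infty)$ is nilpotent;
* $v\in H^0(E)$, and $v(1)$ is a cyclic vector for $\phi(1)$.

Since $z^k\phi$ is a polynomial matrix of bounded degree, $\mathcal B_E$ is locally closed in the product of a Grassmannian and an affine space. Let $\zeta$ denote multiplication by $z$ on $E/E'$.

**Proposition 5.** Over every finite field $\mathbb F=\mathbb F_q$,
$$\sum_E\frac{t^{-\deg E}}{|\operatorname{Aut}E|}\sum_{\mathcal B_E(\mathbb F)}\operatorname{Fl}_{\phi(\infty)}[X]\operatorname{Fl}_\zeta[Y]=q^{nk}\sum_{\lambda\vdash k}(\omega\Delta_{s_\lambda}e_n)[X]\,s_\lambda[Y].$$

The following lemma controls the cyclicity condition.

**Lemma 6.** Let $\psi_1,\dots,\psi_h,\psi\in\overline{\mathbb F}^J$ be linearly independent. Let $\varphi_1,\dots,\varphi_h\in\overline{\mathbb F}^J$ be such that the vectors $\varphi_i-\tau\psi_i$ are independent for every $\tau\in\overline{\mathbb F}$. Then
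$$\nu:\mathbb A^{1+h}\to\mathbb A^J,\qquad(\tau,c)\mapsto\tau\psi+\sum_ic_i(\varphi_i-\tau\psi_i)$$
is finite. If $Z$ is its image, then $\nu^*:H_c^*(Z)\to H_c^*(\mathbb A^{1+h})$ is an isomorphism.

*Proof.* On the projective line with coordinate $\tau$, the sections $\varphi_i-\tau\psi_i$ span a subbundle $\mathcal O^h\subset\mathcal O(1)^J$. Let $\mathcal Q$ be the quotient. Since $\mathcal O(-1)$ has no cohomology, $H^0(\mathcal Q(-1))=\overline{\mathbb F}^J$. So $\varphi\mapsto\varphi-\tau\psi$ identifies $\mathbb A^J$ with the space $\Sigma_0$ of sections of $\mathcal Q$ having a prescribed nonzero value at $\infty$.

Under this identification, $\nu$ is the projection from $\{(\tau,\sigma):\sigma(\tau)=0\}\subset\mathbb P^1\times\Sigma_0$. It is proper with finite fibres, hence finite.

Stratify $Z$ by the degree $d\ge1$ of the zero divisor of $\sigma$, with strata $Z_d$. Let $\Sigma_d^\circ$ be the variety of sections $\sigma'$ with $\tau^d\sigma'\in\Sigma_0$ and no zero on $\mathbb A^1$. Identify $\mathbb A^d$ with the monic polynomials of degree $d$. Multiplication gives bijective morphisms
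$$\mathbb A^d\times\Sigma_d^\circ\to Z_d,\qquad\mathbb A^1\times\mathbb A^{d-1}\times\Sigma_d^\circ\to\nu^{-1}(Z_d).$$
Through them, $\nu$ corresponds to the product of the identity of $\Sigma_d^\circ$ with the multiplication map $\mathbb A^1\times\mathbb A^{d-1}\to\mathbb A^d$, which is finite of degree $d$.

The first bijection is finite, because the variety of pairs consisting of $\sigma$ and a degree $d$ divisor on which $\sigma$ vanishes is projective over $\Sigma_0$. The second is finite because its composite with $\nu$ is. So both induce isomorphisms on $H_c^*$. The multiplication map does too, since it multiplies the only nonzero group by $d$. Thus $\nu^*$ is an isomorphism over each stratum, and the five lemma finishes the proof. ∎

*Proof of Proposition 5.* Apply $\omega$ in both alphabets and take the coefficient of $Y^\beta$. By the dual Cauchy identity, the right side becomes $q^{nk}\Delta_{e_\beta}e_n$. By (4), the left side becomes
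$$\sum_{\mathbf x}\frac{q^{\sum\binom{\gamma_a}2+\sum\binom{\beta_s}2}\prod_i\xi_{x_i}}{|\operatorname{Aut}E_{\mathbf x}|}\,\#\{(\text{chain},\phi,v)\}. \tag{11}$$
Here $\gamma_a=\#\{i:a_i=a\}$, and the chain has type $\beta$ with all $P_s=0$. The map $\phi:E^l\to E$ strictly lowers weights, and $v(1)$ is cyclic for $\phi(1)$.

**Step 1: matrices.** Fix a filling and a chain in its stratum, with basis $g_j$, and put $y_0=N$. Ignoring cyclicity, the pair $(\phi,v)$ amounts to arbitrary vectors $\phi g_j$ of weight less than $y_j$ and a vector $v$ of weight less than $y_0$. Let $D$ be the dimension of this space.

Form the $n\times(n+1)$ matrices, with columns indexed by $0,\dots,n$,
$$\Phi=(v,\phi g_1,\dots,\phi g_n)|_{z=1},\qquad G=(0,g_1,\dots,g_n)|_{z=1}.$$
The linear map $(\phi,v)\mapsto\Phi$ is onto the space of matrices with $\Phi_{ij}=0$ unless $x_i<y_j$. A vector is cyclic if and only if no left eigenvector annihilates it (the Hautus test). So cyclicity means that the rows of $\Phi-\tau G$ are independent for every $\tau\in\overline{\mathbb F}$.

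The matrix $G$ has rank $n$. By the form of the leading terms, $G_{ij}\ne0$ forces either $x_i<y_j$, or that strip $j$ is empty and $x_j=x_i$. The columns of the empty strips with start $x$ remain independent when restricted to the rows with $x_i=x$.

Row operations within such a block, applied to both matrices, preserve the space of $\Phi$ and the rank condition. So we may assume $G_{ij}=\delta_{ij}$ whenever strip $j$ is empty and $x_i=x_j$. If the $x_i$ are distinct, this already holds.

**Step 2: exposing rows.** Choose the rows of $\Phi$ in order of decreasing $x_i$, taking the nonempty strips first within each block. Suppose the first $h$ rows of $\Phi-\tau G$ are independent for all $\tau$. Let $i$ be the next row, $x=x_i$, and $J=\{j\ge0:y_j>x\}$. Then
$$|J|=\#\{j\ge1:x_j>x\}+p_x+\bar w_x,$$
and row $i$ of $\Phi$ ranges over $\mathbb A^J$. Let $Z\subseteq\mathbb A^J$ be the set of choices that destroy independence for some $\tau$.

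* Suppose strip $i$ is nonempty. Then all $h+1$ rows of both matrices are supported on $J$, and $Z$ is the image described in Lemma 6. Put $d_i=|J|-h-1$.
* Suppose strip $i$ is empty. Then column $i$ of $\Phi-\tau G$ vanishes in the earlier rows and equals $-\tau$ in row $i$. So only $\tau=0$ matters, and $Z\cong\mathbb A^h$ is the span of the earlier rows of $\Phi$. Put $d_i=|J|-h$.

In both cases the trace formula gives $|Z(\mathbb F)|=q^{|J|-d_i}$. Within block $x$, the $d_i$ are
$$\bar w_x+p_x-1,\dots,\bar w_x\quad\text{and then}\quad\bar w_x,\dots,\bar w_x-o_x+1. \tag{12}$$
The number of cyclic pairs $(\phi,v)$ is therefore $q^D\prod_i(1-q^{-d_i})$. If some $d_i\le0$, then the first such value is $0$, no cyclic pair exists, and the formula still holds.

**Step 3: exponents.** Let $D_0=\sum_{j\ge1}\#\{\text{monomials of weight}<x_j\}$. Counting monomials gives
$$D=D_0+\#\{j:x_j<N\}+\sum_c\#\{j:x_j<c+N\},$$
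$$\dim\operatorname{End}E_{\mathbf x}=D_0+\sum_a\binom{\gamma_a}2+\sum_x\binom{n_x+1}2.$$
There are $k$ cells, and $\sum_c\#\{j:c\le x_j<c+N\}=\sum_xn_x(w_x+p_x)$. Combining these facts with (7), and then using (12), gives
$$\begin{aligned}\alpha+D+\sum_a\binom{\gamma_a}2-\dim\operatorname{End}E_{\mathbf x}&=nk+\operatorname{inv}-\iota+\sum_x\Big(n_x(\bar w_x+p_x)-\binom{n_x+1}2\Big)\\&=nk+\operatorname{inv}-\iota+\sum_id_i-\sum_xo_x.\end{aligned}$$
By Lemma 1 and (6), the filling contributes to (11) the amount
$$q^{nk+\operatorname{inv}-\iota-\sum o_x}\,\frac{\prod_i\xi_{x_i}(q^{d_i}-1)}{\prod_x(q^{-1};q^{-1})_{n_x}}.$$
Summing with (8) and using (12) gives $q^{nk}$ times the right side of (10). ∎

## 6. Proof of Theorem B

Call an $\mathbb F$-variety *even* if $H_c^i=0$ for odd $i$ and the only eigenvalue of $\operatorname{Fr}$ on $H_c^{2i}$ is $q^i$. A variety filtered by closed subvarieties with even successive differences is even. The total space of an affine-space bundle is even if and only if the base is.

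Write $\operatorname{Aut}E=L\ltimes\mathcal U$. Here $L$ is the group of constant block diagonal matrices, with blocks given by equal $r_i$, and $\mathcal U$ is the unipotent radical. Let $T\subseteq L$ be the diagonal torus.

The basis $v(1),\phi(1)v(1),\dots,\phi(1)^{n-1}v(1)$ defines an $L$-equivariant map $\mathcal B_E\to GL_n$. Hence $L$ and $T$ act freely on the varieties over $\mathcal B_E$ considered below. Their quotients exist, and the quotient maps are Zariski locally trivial, because this holds for $GL_n$.

**Lemma 7.** Let $N=n$, let the $x_i$ have distinct residues modulo $n$, and fix a filling of content $(1^k)$. Let $U$ be the variety of triples $(\text{chain},\phi,v)$ as in (11), with the chain in the stratum of this filling. Then $U/T$ is even.

*Proof.* Assume $U\ne\emptyset$, so that all $d_i\ge1$. Let $U_h$ parametrize a chain in the stratum together with the first $h$ exposed rows of $\Phi$, subject to the independence condition of Step 2.

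The torus scales the coordinates $c_{ij}$ of Lemma 1. It acts on $\Phi$ and $G$ by scaling rows and columns. So the $U_h$ are $T$-varieties, and they are smooth because they are open in affine spaces. The variety $U_0$ is an affine space, and $U\to U_n$ is an equivariant affine-space bundle.

Put $R=H_T^*(\mathrm{pt})$, a polynomial ring in $n$ variables of degree $2$, and put $R_h=H_T^*(U_h)$. Then $R_0=R$, while $R_n=H^*(U/T)$ is finite-dimensional.

By Step 2, $U_{h+1}$ is the complement of the image $\mathcal Z$ of an equivariant map over $U_h$,
$$\nu:U_h\times\mathbb A^{|J|-d}\to U_h\times\mathbb A^J,\qquad d\ge1.$$
This map is finite: it is either a subbundle inclusion or the projection in Lemma 6 taken in a family. On each fibre over $U_h$, it induces an isomorphism between $H_c^*$ of the image and $H_c^*$ of the source. By base change the same holds for the total spaces, and for their finite-dimensional Borel approximations.

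In these approximations, take the long exact sequence in $H_c^*$ for $\mathcal Z\subset U_h\times\mathbb A^J$. Replace $\mathcal Z$ by the source of $\nu$, and apply Poincaré duality to the three smooth spaces. Ignoring Tate twists, we obtain an exact sequence of $R$-linear maps
$$\cdots\to R_h^{\,j-2d}\xrightarrow{\ \partial\ }R_h^{\,j}\to R_{h+1}^{\,j}\to R_h^{\,j-2d+1}\xrightarrow{\ \partial\ }\cdots. \tag{13}$$

It follows that every $R_h$ is a finitely generated $R$-module and that $R_h/\partial R_h\subseteq R_{h+1}$. For $0<s<1$, the Hilbert series therefore satisfy
$$\operatorname{Hilb}_{R_{h+1}}(s)\ge(1-s^{2d})\operatorname{Hilb}_{R_h}(s).$$
Comparing pole orders at $s=1$ shows that the Krull dimension drops by at most one at each step. Since $\dim R_n=0$, we get $\dim R_h\le n-h$.

We now show by induction that $R\to R_h$ is onto, with kernel generated by a homogeneous regular sequence $f_1,\dots,f_h$. Assume this for $h$. Then $\partial$ is multiplication by some $f_{h+1}$ of degree $2d>0$. The ring $R/(f_1,\dots,f_{h+1})$ embeds in $R_{h+1}$, so it has dimension at most $n-h-1$. Because $R$ is Cohen–Macaulay, $f_1,\dots,f_{h+1}$ is a regular sequence. Hence $\partial$ is injective, and (13) gives $R_{h+1}=R/(f_1,\dots,f_{h+1})$.

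Thus $H^*(U/T)$ is generated by Chern classes of line bundles defined over $\mathbb F$. It vanishes in odd degrees, and $\operatorname{Fr}$ acts by $q^i$ in degree $2i$. Poincaré duality on the smooth variety $U/T$ finishes the proof. ∎

Let $\widetilde{\mathcal B}_E\to\mathcal B_E$ parametrize pairs of complete flags stable under $\phi(\infty)$ and $\zeta$.

**Lemma 8.** $\widetilde{\mathcal B}_E/L$ is even.

*Proof.* Stratify by the $\operatorname{Aut}E$-orbit of the flag at $\infty$. The orbits correspond to the $\mathbf x$ with $N=n$, distinct residues, and underlying bundle $E$. Let $U_{\mathbf x}$ be the fibre of $\widetilde{\mathcal B}_E$ over the standard flag of $E_{\mathbf x}$. The corresponding stratum is
$$\widetilde{\mathcal B}_{\mathbf x}=\operatorname{Aut}E\times^{\operatorname{Aut}E_{\mathbf x}}U_{\mathbf x}.$$
A nilpotent operator that preserves a complete flag lowers it strictly. So the paving of Lemma 1 divides $U_{\mathbf x}$ into the varieties $U$ of Lemma 7. Hence $U_{\mathbf x}/T$ is even.

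The group $\operatorname{Aut}E_{\mathbf x}$ is the semidirect product of $T$ and a split unipotent group. Therefore
$$L\backslash(\operatorname{Aut}E\times^TU_{\mathbf x})\cong(\mathcal U\times U_{\mathbf x})/T$$
is an affine-space bundle over both $\widetilde{\mathcal B}_{\mathbf x}/L$ and $U_{\mathbf x}/T$. So every $\widetilde{\mathcal B}_{\mathbf x}/L$ is even. ∎

Now take $k=|\lambda|$. The bundles with fibres $E_\infty$ and $E/E'$ descend to $\mathcal V=\mathcal B_E/L$, together with their nilpotent endomorphisms, and $\widetilde{\mathcal V}=\widetilde{\mathcal B}_E/L$.

Define these varieties over a fixed field $\mathbb F_{q_0}$. For every power $q$ of $q_0$, Proposition 5, formula (5) and Lemma 8 give
$$\langle\Delta_{s_\lambda}e_n,s_{\mu'}\rangle=\sum_Et^{-\deg E}\sum_iq^{\,i-nk-\dim\mathcal U}\,\dim H_c^{2i}(\widetilde{\mathcal B}_E/L)_{\mu,\lambda}.$$
Only finitely many $E$ have a given degree, so this is an identity with $q$ an indeterminate. The right side has nonnegative integer coefficients. The left side is a polynomial in $q,t$ by Theorem A. This proves Theorem B. ∎

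## 7. Proof of Theorem C

Put $k=m-1$. Call an admissible list *standard* if $N=n$, its content is $(1^k)$, and its starts have distinct residues modulo $n$.

**Configurations.** We show that (2) is a bijection from recurrent configurations to standard lists. This is a labelled form of the correspondence in [DL].

By Dhar's criterion, a stable $\kappa$ is recurrent if and only if, after the sink topples, every other vertex can topple once. A top vertex of height $n-i$ becomes unstable exactly at the $i$th bottom toppling. All untoppled bottom vertices have received equally many grains. So it suffices to try the order $a_1,S_1,a_2,S_2,\dots$.

At its turn, $a_i$ holds $m+r_i$ grains. Thus $\kappa$ is recurrent if and only if all $r_i\ge0$. Stability of the bottom vertices means $r_1\le0$, that is, $x_1<n$. The ordering convention means that either $r_{i+1}<r_i+|S_i|$, or equality holds and $a_{i+1}<a_i$. This is exactly the condition $x_{i+1}<y_i$.

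Conversely, a standard list determines through (2) the heights $\kappa(a_i)=r_i+\sum_{j\ge i}|S_j|\ge0$. This proves the bijection. Summing (2) over $i$ gives $\sum_ir_i=\operatorname{level}(\kappa)$.

**Standardization.** Take any admissible list with $k$ cells. Replace the $a_i$ by $1,\dots,n$ in the lexicographic order of $(a_i,r_i,i)$, keep the $r_i$, and replace $N$ by $n$. This preserves the comparisons of shifted positions that define inversions.

It also preserves the truth or falsity of $x_j<x_i$ for $i<j$, of $x_i<y_j$ for nonempty $S_j$, and of $x_{i+1}<y_i$. Indeed, in each case a tie is resolved so that the inequality stays false. So admissibility and crossings are preserved.

Next renumber the labels $1,\dots,k$ in increasing order, numbering equal labels from right to left. This preserves inversions. The result is a standard list, say that of $\kappa$.

The lists that standardize to it are obtained by weakly increasing substitutions for the $a_i$ and for the labels. These must be strict at every step outside $A(\kappa)$ and $A'(\kappa)$ respectively. Theorem A therefore gives
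$$\sum_\kappa q^{\operatorname{dinv}(\kappa)}t^{\operatorname{level}(\kappa)}Q_{A(\kappa)^c}[X]\,Q_{A'(\kappa)^c}[Y]=\sum_{|\beta|=k}Y^\beta\Delta_{e_\beta}e_n=\sum_{\lambda\vdash k}s_{\lambda'}[Y]\,\Delta_{s_\lambda}e_n.$$
The involution $Q_A\mapsto Q_{A^c}$ restricts to $\omega$ on symmetric functions. Applying it in both alphabets gives the formula in (a). The other statements in (a) follow from Theorem B and (1).

**Symmetries.** Taking the coefficient of $X_1\cdots X_nY_1\cdots Y_k$ gives
$$R_{m,n}=\langle\Delta_{e_1}^{m-1}e_n,e_1^n\rangle.$$
This is symmetric in $q,t$ by (M4). For $f$ and $g$ homogeneous of degrees $m$ and $n$, define the bilinear form
$$\Omega(f,g)=\sum_{\nu\vdash n}\frac{M\Pi_\nu}{\eta_\nu}\,f[B_\nu]\,\langle\tilde H_\nu,\omega g\rangle.$$
By (M3), $\Omega(\tilde H_\mu[MX],\tilde H_\nu[MX])=M\Pi_\nu\tilde H_\mu[MB_\nu]$, which is symmetric in $\mu$ and $\nu$. These functions form bases, so $\Omega(f,g)=\Omega(g,f)$ for all $f,g$. By (M1), $R_{m,n}=\Omega(e_1^m,e_1^n)$. Hence $R_{m,n}=R_{n,m}$. ∎
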